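# STABLE EXPONENTIAL CURVATURE GROWTH FOR IMMORTAL RICCI FLOWS

Claude

*Autonomous unpublished manuscript*

**ABSTRACT:** For every $n\ge 5$ we find a closed $n$-manifold and a nonempty open set of metrics on it whose Ricci flows exist for all time and have exponentially growing curvature. The manifold is a twisted K3 bundle over a torus. The flows converge to a flat orbifold, while sixteen families of Eguchi–Hanson spaces shrink onto its singular set. We determine the exact growth rate. The Ricci curvature stays bounded and the scalar curvature decays exponentially. In particular, the exponential curvature bound of Kotschwar–Munteanu–Wang is attained in these dimensions.

## I. INTRODUCTION

### I.1. BACKGROUND AND MOTIVATION

A solution of the Ricci flow

$$\partial_t g=-2\,\mathrm{Ric}(g)\tag{1.1}$$

on a closed manifold is called immortal if it exists for all $t\ge0$. Hamilton [9] divided such solutions into Type III, for which $|\mathrm{Rm}|\le C/t$, and Type IIb, which are the others. In dimensions two and three only Type III occurs. The three-dimensional case is a theorem of Bamler [1].

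In higher dimensions there are many Type IIb solutions. Nonflat Ricci-flat metrics are the simplest ones, and those which are linearly stable and integrable attract all nearby flows (Šešum [16]). Kähler examples are studied by Tosatti–Zhang [18] and Lott [14]. Deruelle–Ozuch [6] constructed finite-dimensional families of four-dimensional immortal flows which approach negative Einstein orbifolds after rescaling. Their curvature behaves like a power of $t$. For a hyperbolic orbifold it decays like $t^{-2/3}$.

There is also a general upper bound. Šešum [15] proved that a flow with bounded Ricci curvature has no finite-time singularity. Kotschwar–Munteanu–Wang [11] made this quantitative. For an immortal flow on a closed manifold their estimate gives

$$\sup_{M\times[0,\infty)}|\mathrm{Ric}|<\infty\quad\Longrightarrow\quad \max_M|\mathrm{Rm}|(\cdot,t)\le Ce^{Ct}.\tag{1.2}$$

These results leave two questions.

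1. Can the curvature of an immortal flow on a closed manifold grow faster than every power of $t$? In particular, is (1.2) attained?
2. Can the curvature be unbounded as $t\to\infty$ for an open set of initial metrics?

To our knowledge, no example of either kind was known. We answer both questions affirmatively in every dimension $n\ge5$.

### I.2. MAIN RESULTS

Put $d=n-4$ and

$$B=\mathbb R^d/\pi\mathbb Z^d,\qquad O=(\mathbb R^4/\pi\mathbb Z^4)/\{\pm1\}.$$

The coordinates on $B$ are $s=(s^1,\dots,s^d)$. The orbifold $O$ has sixteen singular points, and resolving them gives the K3 surface. An Eguchi–Hanson resolution of one point is specified by a vector $\zeta\in\mathbb R^3\setminus\{0\}$. Its length scale is $|\zeta|^{1/2}$, and $\zeta$ and $-\zeta$ give the same space. We resolve all the singular points of the fibre $O\times\{s\}$ with a parameter proportional to

$$z_0(s)=(\cos s^1,\,0,\,\sin s^1).\tag{1.3}$$

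Since $z_0$ changes sign when $s^1$ increases by $\pi$, this defines a K3 bundle $M^n\to B$. The construction is given in Sect. II.

**Theorem 1.1.** *Let $n\ge5$. There is a nonempty set $\mathcal U$ of smooth metrics on $M^n$, open in the $C^3$ topology, such that the Ricci flow starting from any $g_0\in\mathcal U$ has the following properties.*

*(i) It exists for all $t\ge0$. As $t\to\infty$ it converges, in the Gromov–Hausdorff sense and in volume, to a product of flat metrics on $O\times B$.*

*(ii) Let $L$ be the distance between the hyperplanes $\{s^1=0\}$ and $\{s^1=\pi\}$ in the universal cover of the limiting torus $B$, and put $\lambda=\pi^2/L^2$. Then*

$$\lim_{t\to\infty}e^{-\lambda t}\max_M|\mathrm{Rm}|(\cdot,t)\quad\text{exists and lies in }(0,\infty).\tag{1.4}$$

*(iii) The Ricci and scalar curvatures satisfy*

$$|\mathrm{Ric}|\le C,\qquad |R|\le Ce^{-\lambda t}\qquad\text{on }M\times[0,\infty).\tag{1.5}$$

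*(iv) If $t_j\to\infty$ and $P_j$ maximizes $|\mathrm{Rm}|(\cdot,t_j)$, then $(M,e^{\lambda t_j}g(t_j),P_j)$ subconverges smoothly to the product of an Eguchi–Hanson space with $\mathbb R^{n-4}$.*

When $n=5$, the number $L$ is the length of the limiting circle.

### I.3. SOME REMARKS ON THEOREM 1.1

*I. The role of the twist.*

If the sixteen parameters are allowed to depend on $(s,t)$, then to leading order (1.1) makes each of them solve the linear heat equation

$$\partial_t\zeta=\Delta_B\zeta .\tag{1.6}$$

On our bundle $\zeta$ is antiperiodic in $s^1$, so (1.6) has no constant mode. Its slowest solutions are $e^{-\lambda t}(a\cos s^1+b\sin s^1)$ with $a,b\in\mathbb R^3$. They have no zeros when $a$ and $b$ are independent, which is an open condition. The curvature is comparable to $1/\min|\zeta|$, and this explains both the rate and the stability.

*II. Sharpness of (1.2).*

Passing to a double cover gives examples on a manifold which also carries Ricci-flat metrics.

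**Corollary 1.2.** *For every $n\ge5$ there is an immortal Ricci flow on $K3\times T^{n-4}$ with bounded Ricci curvature, bounded diameter and volume bounded below, such that $\max|\mathrm{Rm}|\ge ce^{\lambda t}$ for some $c,\lambda>0$. Hence the right-hand side of (1.2) cannot be replaced by $e^{o(t)}$, even under these additional bounds.*

We do not treat $n=4$. We also do not decide whether growth faster than exponential can occur. By (1.2), it would require unbounded Ricci curvature.

*III. Comparison with earlier work.*

The closest constructions are those of Brendle–Kapouleas [4] and Deruelle–Ozuch [6], which build on Biquard's obstruction theory [3]. In [4], Eguchi–Hanson spaces are glued into $T^4/\{\pm1\}$ to produce an ancient flow with curvature of order $(-t)^{1/2}$. In both papers the bubbles sit at isolated points, and their parameters obey ordinary differential equations. From [4] we take the description of the kernel on the Eguchi–Hanson space and the method of deriving weighted estimates from Liouville theorems.

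The family of Eguchi–Hanson spaces over $\mathbb R^3\setminus\{0\}$ is the simplest case of Kronheimer's construction [12]. Joyce–Karigiannis [10] used bundles of such spaces to resolve non-isolated singularities, and Donaldson [8] studied adiabatic equations for the periods of K3 fibrations.

Twisting along a periodic direction to make a bubble shrink exponentially is a mechanism due to Chen–Kim–Yu [5], who obtained it for harmonic map bubbles in a liquid crystal flow. There the twist is an exact symmetry of the solution. Here it is the monodromy of a bundle, and the initial metrics need no symmetry.

### I.4. ORGANIZATION OF THE ARTICLE

Sect. II constructs a family of approximate solutions and couples the Ricci–DeTurck flow to equations for its parameters. Sect. III contains the linear estimate and the estimates of the modulation parameters. Theorem 1.1 and Corollary 1.2 are proved in Sect. IV by a continuity argument.

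We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $n$. The Hölder exponent is always $\alpha=1/4$.

## II. THE MODULATED METRICS AND THEIR EQUATIONS

Identify $\mathbb R^4$ with the quaternions $\mathbb H$ and $\mathbb R^3$ with $\operatorname{Im}\mathbb H$. On $\mathbb H\setminus\{0\}$ let $V_0,V_1,V_2,V_3$ be the vector fields $y,\mathbf iy,\mathbf jy,\mathbf ky$, and let $\eta_0,\dots,\eta_3$ be the dual coframe. Put

$$g_X=\frac{|y|^4}{w}(\eta_0^2+\eta_1^2)+w\,(\eta_2^2+\eta_3^2),\qquad w=(1+|y|^4)^{1/2}.\tag{2.1}$$

The completion of $(\mathbb H\setminus\{0\})/\{\pm1\}$ in this metric is the Eguchi–Hanson space $X\cong T^*\mathbb{CP}^1$. It is hyperkähler, its volume form is the Euclidean one, and left multiplications by $e^{\mathbf i\tau}$ and by $\mathbf j$ are isometries.

The fields $V_0$, $V_1$ and $Y_a=|y|^2w^{-1}V_a$ for $a=2,3$ extend smoothly to $X$. For the last two, note that the dual forms $|y|^2\eta_a$ are, up to a constant, the real and imaginary parts of the tautological form. Define

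$$o_1=g_X-\tfrac12\mathcal L_{V_0}g_X,\qquad o_2=\tfrac12\mathcal L_{Y_2}g_X,\qquad o_3=\tfrac12\mathcal L_{Y_3}g_X .$$

Let $\Delta_L$ denote the Lichnerowicz Laplacian, with principal part $\operatorname{tr}\nabla^2$.

**Lemma 2.1** ([4], Sect. 2 and Proposition 5.1; see also [3]). *The tensors $o_a$ are trace-free and divergence-free, and satisfy $\Delta_Lo_a=0$ and $\langle o_a,o_b\rangle=4w^{-4}\delta_{ab}$. Every symmetric two-tensor $h$ on $X$ with $\Delta_Lh=0$ and $|h|=O(|y|^{-\delta})$ for some $\delta>0$ is a linear combination of them.*

Now let $U(1)$ act on $(\mathbb H\setminus\{0\})\times X$ by $(q,y)\mapsto(e^{\mathbf i\tau}q,e^{\mathbf i\tau}y)$. The quotient is a fibre bundle over $\mathbb R^3\setminus\{0\}$ with projection $\zeta=\bar q\,\mathbf i\,q$. We give the fibre $X_\zeta$ the metric $g_\zeta=|q|^2g_X$. The function $x=\bar qy$ identifies the complement of the central sphere in $X_\zeta$ with $(\mathbb R^4\setminus\{0\})/\{\pm1\}$. We write $r=|x|$.

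We define a connection on this bundle by declaring horizontal the vectors

$$\dot q=aq,\qquad \dot y=-a_0V_0+a_1V_1+a_2Y_2+a_3Y_3,\qquad a=a_0+a_1\mathbf i+a_2\mathbf j+a_3\mathbf k.\tag{2.2}$$

This distribution is $U(1)$-invariant and contains the generator of the action, so it descends to the quotient. The map $(q,y)\mapsto(\mathbf jq,\mathbf jy)$ induces an involution covering $\zeta\mapsto-\zeta$. It preserves $x$, the fibre metrics and the connection. We use it to identify $X_\zeta$ with $X_{-\zeta}$.

For a constant vector $v\in\mathbb R^3$ let $\tilde v$ be its horizontal lift. In the coordinates $(\zeta,x)$ we write $\tilde v=(v,Y_\zeta(v))$. Put

$$o_\zeta(v)=\mathcal L_{\tilde v}\,g_\zeta,\qquad S_\zeta(u,v)=\mathcal L_{\tilde u}\big(g_\zeta^{-1}o_\zeta(v)\big),\qquad F_\zeta(u,v)=[\tilde u,\tilde v].$$

The first two are tensors on the fibre, and the last is a vertical vector field. Bilinear forms and endomorphisms are identified by $g_\zeta$.

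**Lemma 2.2.** *(a) The tensors $o_\zeta(v)$ are trace-free and divergence-free, and they form the decaying kernel of $\Delta_L$ on $X_\zeta$. Parallel transport preserves $r$ and the volume form of the fibres. Moreover*

$$\int_{X_\zeta}\langle o_\zeta(u),o_\zeta(v)\rangle=\pi^2\,u\cdot v,\qquad \int_{X_\zeta}\langle S_\zeta(u,u),o_\zeta(v)\rangle=0.\tag{2.3}$$

*(b) Let $\varrho=(r^4+|\zeta|^2)^{1/4}$. For unit vectors $u,v$,*

$$|\mathrm{Rm}(g_\zeta)|\lesssim\frac{|\zeta|^2}{\varrho^{6}},\qquad |o_\zeta(v)|\lesssim\frac{|\zeta|}{\varrho^{4}},\qquad |S_\zeta(u,v)|\lesssim\frac1{\varrho^{4}},\qquad |F_\zeta(u,v)|\lesssim\frac1{\varrho^{3}}.\tag{2.4}$$

*Where $r^2\ge|\zeta|$ we also have $|g_\zeta-g_{\rm eucl}|\lesssim|\zeta|^2r^{-4}$ and $|Y_\zeta(v)|\lesssim|\zeta|r^{-3}$. In all these bounds, a derivative along the fibre contributes a factor $\varrho^{-1}$ and a derivative in $\zeta$ contributes a factor $|\zeta|^{-1}$.*

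**Proof.** Along the vector (2.2) we have

$$\dot\zeta=2\bar q\,(a_0\mathbf i+a_2\mathbf k-a_3\mathbf j)\,q,\qquad o_\zeta(\dot\zeta)=2|q|^2(a_0o_1+a_2o_2+a_3o_3),$$

$$\dot x=(|y|^2w^{-1}-1)\,\bar q\,(a_2\mathbf j+a_3\mathbf k)\,y .$$

Thus $r=|q||y|$ is constant. The volume form is preserved because $o_\zeta$ is trace-free. Lemma 2.1 gives the remaining statements about $o_\zeta$, together with

$$\langle o_\zeta(u),o_\zeta(v)\rangle=4|\zeta|^2\varrho^{-8}\,u\cdot v.$$

Integrating against $\pi^2r^3dr$ proves the first identity in (2.3).

The maps $(q,y)\mapsto(qc,y)$, for $c\in\mathbb H\setminus\{0\}$, preserve the connection and multiply the fibre metrics by $|c|^2$. They act transitively on the base by linear similarities. It therefore suffices to check (b) at $\zeta=\mathbf i$, where it follows from the formulas above and from $|y|^2w^{-1}-1=O(|y|^{-4})$.

Finally put $b(u,v,v')=\int\operatorname{tr}\big(S_\zeta(u,v)\,g_\zeta^{-1}o_\zeta(v')\big)$. Differentiating the first identity in (2.3) along $\tilde u$ shows that $b$ is skew in its last two arguments. Also

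$$S_\zeta(u,v)-S_\zeta(v,u)=g_\zeta^{-1}\mathcal L_{F_\zeta(u,v)}g_\zeta-\big[g_\zeta^{-1}o_\zeta(u),\,g_\zeta^{-1}o_\zeta(v)\big].$$

The first term on the right is $L^2$-orthogonal to $o_\zeta(v')$ by integration by parts, using (2.4). The second is skew-adjoint, so it is pointwise orthogonal to $o_\zeta(v')$. Hence $b$ is symmetric in its first two arguments, and therefore $b=0$. ∎

We next parametrize the flat metrics. Fix a smooth function $\psi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. For a symmetric $4\times4$ matrix $A$ near $I$, define a diffeomorphism of $O$ by

$$\Psi_A(p+x)=p+x+\psi(|x|)(A^{-1/2}-I)x$$

near each singular point $p$, and by the identity elsewhere. The flat metric $\beta_A=\Psi_A^*A$ is Euclidean on the sixteen balls $\{|x|\le\frac12\}$.

Let $\sigma$ be a constant metric on $B$, and put $\gamma=(A,\sigma)$. The variation of $\beta_A+\sigma$ in the direction $\dot\gamma$ is denoted by $\Xi_A(\dot\gamma)$. At $A=I$ it differs from the constant tensor $\dot\gamma$ by a Lie derivative of the Euclidean metric. Consequently

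$$\text{the average of }\Xi_I(\dot\gamma)\text{ over }O\times B\text{ is }\dot\gamma.\tag{2.5}$$

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Given sixteen small nonzero vectors $\zeta=(\zeta_p)$, form a closed four-manifold $N_\zeta$ by replacing the ball $\{|x|<\frac12\}$ about each $p$ with $\{r<\frac12\}\subset X_{\zeta_p}$. On these pieces we use the metric $\chi(r)g_{\zeta_p}+(1-\chi(r))g_{\rm eucl}$, and the connection obtained by replacing $Y$ with $\chi(r)Y$. Elsewhere we use $\beta_A$ and the trivial connection, and we set $r=\frac12$.

Let $\hat o_p(v)$ be the derivative of this fibre metric along the horizontal lift of a variation $v$ of $\zeta_p$. It equals $o_{\zeta_p}(v)$ for $r\le\frac14$ and vanishes outside the $p$-th piece. The bounds (2.4) persist after the cutoff. We drop the index $p$ when working in one piece.

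Suppose now that $\gamma=\gamma(t)$ and $\zeta_p=\zeta_p(s,t)$, where $\zeta_p$ changes sign under $s^1\mapsto s^1+\pi$ and is $\pi$-periodic in the other variables. The spaces $N_{\zeta(s,t)}$ form a bundle with connection over $B\times[0,T]$. Let $H_i$ and $\mathbf t$ be the horizontal lifts of $\partial/\partial s^i$ and $\partial/\partial t$.

On each time slice define $\hat g$ to agree with the fibre metric on vertical vectors, to make each $H_i$ orthogonal to the fibres, and to satisfy $\hat g(H_i,H_j)=\sigma_{ij}$. Our initial parameters are

$$\zeta_p(s,0)=\epsilon_0^2z_0(s),\qquad \gamma(0)=I,\tag{2.6}$$

with $\epsilon_0$ small. We define $M$ to be the slice $t=0$. The flow of $\mathbf t$ identifies every other slice with $M$. On tensors, $\partial_t$ means $\mathcal L_{\mathbf t}$.

Introduce the reference scale, the normalized parameters and two weights:

$$\epsilon(t)^2=\epsilon_0^2\exp\Big(-\int_0^t\sigma^{11}\Big),\qquad z_p=\epsilon^{-2}\zeta_p,\qquad \rho=(r^4+\epsilon^4)^{1/4},\qquad \omega=\frac{\epsilon^3}{\rho}.$$

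Here $\sigma^{ij}$ is the inverse of $\sigma_{ij}$. Hölder norms of functions of $(s,t)$ are parabolic, and are taken over time intervals of length at most one. We call the parameters *admissible* on $[0,T]$ if

$$\text{(A.1)}\quad\|z_p-z_0\|_{C^{2,\alpha}}\le\tfrac12\ \text{ for all }p,\qquad\qquad \text{(A.2)}\quad\sup|\gamma-I|+\|\dot\gamma\|_{C^{\alpha/2}}\le\epsilon_0 .$$

In that case $\frac12\le|z_p|\le\frac32$, and $\rho$ is comparable to $\varrho$.

Around each point of $M\times[0,T]$ take a backward parabolic cylinder of radius $c\rho$, with $c$ small and fixed, truncated at $t=0$. Where $r\ge\epsilon$ use the coordinates $(x,s,t)$. Where $r\le\epsilon$ use $(y,s,t)$, by means of a local section $q(\zeta)$. Express tensors in the frame formed by the $H_i$ and the vertical coordinate fields, normalized to have length comparable to one. We write $|h|_{l,\alpha}$ for the parabolic $C^{l,\alpha}$ norm of these components after the cylinder is rescaled to unit size. Taking suprema over $M\times[0,T]$, put

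$$\|h\|_\infty=\sup\frac{|h|}{\omega},\qquad \|h\|_l=\sup\frac{|h|_{l,\alpha}}{\omega}\quad(l=0,2),\qquad \|f\|_*=\sup\frac{\rho^2|f|_{0,\alpha}}{\omega}.$$

The purely spatial version of $\|\cdot\|_2$ at $t=0$ is denoted by $\|\cdot\|_{\rm in}$.

The choice of frame avoids a loss of derivatives. Indeed,

$$[H_i,H_j]=F(\partial_i\zeta,\partial_j\zeta),\qquad[\mathbf t,H_i]=F(\partial_t\zeta,\partial_i\zeta).\tag{2.7}$$

Brackets with vertical coordinate fields also contain only first derivatives of $\zeta$. Thus the Christoffel symbols of $\hat g$ in this frame contain no second derivatives of $\zeta$. For admissible parameters, $\partial_t-\Delta_L$ is therefore a uniformly parabolic system on each rescaled cylinder, with scalar principal part and uniformly $C^\alpha$ coefficients. From now on, norms and operators refer to $\hat g$ unless stated otherwise.

**Lemma 2.3.** *For admissible parameters,*

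$$\partial_t\hat g+2\,\mathrm{Ric}(\hat g)=\sum_p\hat o_p(\partial_t\zeta_p-\Delta_\sigma\zeta_p)+\Xi_A(\dot\gamma)+E,\tag{2.8}$$

*where*

$$|E|_{0,\alpha}+|\mathrm{Ric}(\hat g)|\lesssim\epsilon^4\rho^{-4},\qquad|\mathrm{Rm}(\hat g)|_{0,\alpha}\lesssim\epsilon^4\rho^{-6}.\tag{2.9}$$

*On $\{r\le\frac14\}$ we have $|\mathrm{Rm}(\hat g)|=|\mathrm{Rm}(g_\zeta)|+O(\epsilon^4\rho^{-5})$. For every $(s,t)$ and every unit vector $v$,*

$$\Big|\int_{X_\zeta}\chi(2r)\,\langle E,o_\zeta(v)\rangle\Big|\lesssim\epsilon^4.\tag{2.10}$$

**Proof.** The vertical part of $\partial_t\hat g$ is $\sum_p\hat o_p(\partial_t\zeta_p)$ plus the variation of $\beta_A$. The horizontal part is $\dot\sigma$. By (2.7), the mixed part is $-\langle F(\partial_t\zeta,\partial_i\zeta),\cdot\rangle$, which is $O(\epsilon^4\rho^{-3})$.

Outside the sixteen pieces $\hat g$ is flat and $E=0$. On $\{\frac14\le r\le\frac12\}$, all contributions to $E$ and to the curvature are $O(\epsilon^4)$.

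Consider $\{r\le\frac14\}$. At the given time choose linear coordinates on $B$ that are orthonormal for $\sigma$. The second fundamental forms of the fibres are $K_i=\frac12o_\zeta(\partial_i\zeta)$. Put $F_{ij}=[H_i,H_j]$. Then

$$|K_i|\lesssim\epsilon^4\rho^{-4},\qquad|F_{ij}|\lesssim\epsilon^4\rho^{-3}.$$

The base is flat, the fibres are Ricci-flat, and each $K_i$ is trace-free and divergence-free. For vertical $U$, O'Neill's formulas [2, Chapter 9] reduce to

$$\begin{aligned}
\mathrm{Ric}(U,U)&=-\sum_i\big\langle\mathcal L_{H_i}(g_\zeta^{-1}K_i)U,U\big\rangle+\frac14\sum_{i,j}\langle F_{ij},U\rangle^2,\\
\mathrm{Ric}(H_i,H_j)&=-\langle K_i,K_j\rangle-\frac12\sum_l\langle F_{il},F_{jl}\rangle,\\
\mathrm{Ric}(H_i,\cdot)|_{\rm vertical}&=\mathcal L_HF*1+K*F.
\end{aligned}$$

Here $*$ denotes contractions with universal coefficients. Since

$$2\,\mathcal L_{H_i}(g_\zeta^{-1}K_i)=g_\zeta^{-1}o_\zeta(\partial_i^2\zeta)+S_\zeta(\partial_i\zeta,\partial_i\zeta),$$

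the vertical part of $E$ is

$$-\sum_iS_\zeta(\partial_i\zeta,\partial_i\zeta)+O(\epsilon^8\rho^{-6}).\tag{2.11}$$

Apart from the curvature of the fibre, each term of $\mathrm{Rm}(\hat g)$ is either a first derivative of $K$ or $F$, or quadratic in them. All the expressions above involve at most $\partial_s^2\zeta$ and $\partial_t\zeta$. So (2.4) and (A.1) give the pointwise and Hölder bounds.

By (2.3), the first term in (2.11) contributes to (2.10) only through the region $r\ge\frac18$, and this contribution is $O(\epsilon^6)$. The second contributes at most $C\int\epsilon^{10}\rho^{-10}\lesssim\epsilon^4$. Here and below we use

$$\int_{X_\zeta}\rho^{-a}\le C_a\,\epsilon^{4-a}\qquad(a>4).\tag{2.12}$$

∎

The parameters will be driven by two projections of a symmetric two-tensor $h$. The first is $\theta_p=\theta_p[h](s,t)\in\mathbb R^3$, defined by

$$\theta_p\cdot v=\pi^{-2}\int_{X_{\zeta_p}}\chi(2r)\,\langle h,o_{\zeta_p}(v)\rangle\qquad(v\in\mathbb R^3).\tag{2.13}$$

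It is antiperiodic in $s^1$, like $\zeta_p$. The second, $\bar h(t)$, is the pair of symmetric matrices obtained by averaging

$$(1-\chi(r/\epsilon))\,h(\partial_{x^a},\partial_{x^b})\qquad\text{and}\qquad(1-\chi(r/\epsilon))\,h(H_i,H_j)$$

over $O\times B$ with respect to Lebesgue measure.

We study the following system for $(g,\zeta,\gamma)$, in which $h=g-\hat g$ and $W^c=g^{ab}(\Gamma(g)-\Gamma(\hat g))^c_{ab}$:

$$\left\{\begin{aligned}
&\partial_tg=-2\,\mathrm{Ric}(g)+\mathcal L_Wg,\\
&\partial_t\zeta_p-\Delta_\sigma\zeta_p=\epsilon^{-2}\theta_p[h],\\
&\dot\gamma=4\bar h .
\end{aligned}\right.\tag{2.14}$$

The initial data are (2.6) and $g(0)=g_0$. Pulling back $g$ by the flow of $-W$ gives the Ricci flow starting from $g_0$; this is DeTurck's argument [7].

The linearization of the right-hand side of the first equation at $g=\hat g$ is $\Delta_L$. The remainder $Q$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\mathrm{Rm}*h*h$, with coefficients smooth in $h$ (see [17, Lemma 2.1]). By (2.8),

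$$\mathcal Ph:=\partial_th-\Delta_Lh+\sum_p\hat o_p\big(\epsilon^{-2}\theta_p[h]\big)+4\,\Xi_A(\bar h)=Q-E.\tag{2.15}$$

Whenever $|h|_{2,\alpha}$ is small,

$$|Q|_{0,\alpha}\lesssim\rho^{-2}|h|_{2,\alpha}^2.\tag{2.16}$$

**Lemma 2.4.** *For smooth $g_0$, the system (2.14) has a smooth solution for a short time. A solution on a finite interval $[0,T)$ extends beyond $T$ if its parameters are admissible and $|h|_{2,\alpha}$ stays uniformly small.*

**Proof.** Near a time $t_0$, identify $N_\zeta$ with $N_{\zeta(s,t_0)}$ by parallel transport along the segment joining the two parameters. Then $\hat g$ is a smooth function of $(\zeta,\partial_s\zeta,\gamma)$. The field $\mathbf t$ differs from the coordinate time field by a vertical field depending smoothly on $(\zeta,\partial_t\zeta)$.

In this trivialization the first equation of (2.14) is strictly parabolic for $g$. Its coefficients contain at most $\partial_s^3\zeta$ and $\partial_s\partial_t\zeta$. The right-hand sides of the other two equations contain no derivatives of $g$, and $\theta_p$ contains no derivatives of $\zeta$.

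Hence, for a short time, a given $g\in C^{2,\alpha}$ determines $\zeta\in C^{4,\alpha}$ and $\gamma,\epsilon\in C^{1,\alpha/2}$, with Lipschitz dependence. The resulting coefficients in the first equation have one more derivative than Schauder theory requires. Their differences in $C^\alpha$ therefore carry a positive power of the length of the time interval. The usual contraction argument gives a solution, and the same gain of derivatives gives smoothness.

Under the assumptions of the last assertion, $\epsilon$ is bounded below and $\theta_p$ is bounded in $C^{2,\alpha}$. So $\zeta_p$ is bounded in $C^{4,\alpha}$. Iterating the regularity argument bounds all derivatives up to time $T$, and the solution can be restarted there. ∎

## III. ESTIMATES OF THE PERTURBATION AND THE MODULATION PARAMETERS

### III.1. LIOUVILLE THEOREMS

Three model problems arise from $\mathcal P$ as $\epsilon\to0$.

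**Lemma 3.1.** *Let $h$ be a symmetric two-tensor defined for $t\le0$, or for $t_*\le t\le0$ with $h(\cdot,t_*)=0$. Then $h\equiv0$ in each of the following cases, where the bounds are assumed for $l=0,1,2$.*

*(a) The space is $X_z\times\mathbb R^d$ with $z\neq0$, we have $|\nabla^lh|\le C(1+r)^{-1-l}$, and*

$$\partial_th=\Delta_Lh-o_z(\theta),\qquad\theta\cdot v=\pi^{-2}\int_{X_z}\langle h,o_z(v)\rangle.$$

*(b) The space is $(\mathbb R^4\setminus\{0\})\times\mathbb R^d$, we have $|\nabla^lh|\le Cr^{-1-l}$, and $\partial_th=\Delta h$.*

*(c) The space is the regular part of the Euclidean orbifold $O\times B$, we have $|\nabla^lh|\le Ce^{-3t/2}r^{-1-l}$, and $\partial_th=\Delta h-4\,\Xi_I(\bar h)$, where $\bar h$ is the average of $h$.*

**Proof.** If $h$ vanishes at an initial time, extend it by zero. The extension is a weak solution, so we may assume that $h$ is defined for all $t\le0$.

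*(a)* Pair the equation with $o_z(v)$ and integrate over $X_z$. The boundary terms vanish, and (2.3) gives $\partial_t\theta=\Delta_s\theta-\theta$. Since $\theta$ is bounded, the maximum principle gives $\theta=0$. Thus $\partial_th=\Delta_Lh$.

We claim that any subsolution $u$ of the heat equation on $X_z\times\mathbb R^d\times(-\infty,0]$ with $0\le u\le C(1+r)^{-1}$ vanishes. The space $X_z$ is Ricci-flat and has Euclidean volume growth. So its heat kernel at time $\tau$ has mass one and is at most $C\tau^{-2}$, by Li–Yau [13]. Comparison from time $t-\tau$ gives

$$u(\cdot,t)\le C(R^{-1}+R^4\tau^{-2})\qquad\text{for all }R,\tau\ge1.$$

Let $\tau\to\infty$ and then $R\to\infty$. This proves the claim.

The functions $h(\partial_{s^i},\partial_{s^j})$, the trace of $h$ on $X_z$, and the one-forms $h(\partial_{s^i},\cdot)|_{X_z}$ solve the heat equation for the connection Laplacian. By Kato's inequality and the claim, they vanish.

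What remains is a section of $S_0^2T^*X_z\cong\Lambda^+\otimes\Lambda^-$. The bundle $\Lambda^+$ has a parallel frame. In this frame $h$ is a triple of anti-self-dual forms $\varphi_a$, and $\Delta_L$ on $X_z$ acts on each of them as $-(dd^*+d^*d)$.

The one-forms $d^*\varphi_a$, with $d^*$ taken along $X_z$, again solve the heat equation for the connection Laplacian. They are $O((1+r)^{-2})$, so they vanish. By anti-self-duality $d\varphi_a=0$ as well. Hence $h(\cdot,s,t)$ lies in the decaying kernel of $\Delta_L$ on $X_z$. Lemma 2.2 gives $h=o_z(\theta)=0$.

*(b)* The set $\{r=0\}$ has codimension four, so the bounds on $h$ and $\nabla h$ show that the equation holds across it in distributions. The heat kernel representation gives $|h(\cdot,t)|\le C\sup e^{\tau\Delta}r^{-1}\le C\tau^{-1/2}$ for every $\tau>0$. Thus $h=0$.

*(c)* Lift $h$ to $\mathbb R^n/\pi\mathbb Z^n$. As in (b), the equation holds across the singular set. The mixed components of $h$ are odd in $x$ and have average zero. By (2.5), $\frac{d}{dt}\bar h=-4\bar h$. Since $|\bar h|\le Ce^{-3t/2}$ as $t\to-\infty$, this forces $\bar h=0$.

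The first nonzero eigenvalue of the torus is $4$. For $t'<t$ we obtain

$$\|h(t)\|_{L^2}\le e^{-4(t-t')}\|h(t')\|_{L^2}\le Ce^{-4t}e^{5t'/2}.$$

Let $t'\to-\infty$. ∎

### III.2. THE LINEAR ESTIMATE

We first record the size of the two projections. The integrand in (2.13) is at most $C\epsilon^5\rho^{-5}\|h\|_\infty$, and horizontal transport preserves $r$ and the fibre volume. By (2.12),

$$|\theta_p|\lesssim\epsilon^4\|h\|_\infty,\qquad[\theta_p]_{\alpha}\lesssim\epsilon^{4-\alpha}\|h\|_0,\qquad\epsilon|\partial_s\theta_p|+\epsilon^2|\partial_t\theta_p|\lesssim\epsilon^4\|h\|_2.\tag{3.1}$$

Since $r^{-1-\alpha}$ is integrable on $O$,

$$\|\bar h\|_{C^{\alpha/2}}\lesssim\epsilon^3\|h\|_0.\tag{3.2}$$

The Hölder norms in these two formulas are taken on $[t-1,t]\cap[0,T]$, with $\epsilon=\epsilon(t)$. It follows that

$$\frac{\rho^2}{\omega}\big|\hat o_p(\epsilon^{-2}\theta_p)\big|_{0,\alpha}\lesssim\Big(\frac\epsilon\rho\Big)^{1-\alpha}\|h\|_0,\qquad\frac{\rho^2}{\omega}\big|\Xi_A(\bar h)\big|_{0,\alpha}\lesssim\rho^3\|h\|_0.\tag{3.3}$$

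**Lemma 3.2.** *There is $C_0=C_0(n)\ge1$ with the following property. If $\epsilon_0$ is sufficiently small, $T<\infty$, and the parameters are admissible on $[0,T]$, then every smooth $h$ satisfies*

$$\|h\|_2\le C_0\big(\|\mathcal Ph\|_*+\|h(0)\|_{\rm in}\big).\tag{3.4}$$

*Neither $C_0$ nor the smallness of $\epsilon_0$ depends on $T$.*

**Proof.** Apply the Schauder estimate on each rescaled cylinder and use (3.3). This gives

$$\|h\|_2\lesssim\|h\|_0+\|\mathcal Ph\|_*+\|h(0)\|_{\rm in}.$$

By interpolation, $\|h\|_0$ may be replaced by $\|h\|_\infty$ on the right. It therefore suffices to bound $\|h\|_\infty$ by the right-hand side of (3.4).

Suppose this fails. Then there are $\epsilon_{0,j}\to0$, admissible parameters on intervals $[0,T_j]$, and tensors $h_j$ with

$$\|h_j\|_\infty=1,\qquad\|h_j\|_2\lesssim1,\qquad\|\mathcal Ph_j\|_*+\|h_j(0)\|_{\rm in}\to0.$$

Choose $(P_j,t_j)$ at which $|h_j|\ge\omega/2$. Let $\rho_j$, $\epsilon_j$, $\omega_j$ be the values of $\rho$, $\epsilon$, $\omega$ there, and shift $t_j$ to $0$. By (A.2), $\gamma\to I$ uniformly. After passing to a subsequence, one of three cases occurs.

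*Case 1: $\rho_j/\epsilon_j$ is bounded.* Rescale lengths by $\epsilon_j^{-1}$ and time by $\epsilon_j^{-2}$, and divide the components of $h_j$ by $\epsilon_j^2$. By (A.1), the background converges to a static product $X_z\times\mathbb R^d$ with $\frac12\le|z|\le\frac32$. The term containing $\bar h$ disappears by (3.3). The rescaled integrals (2.13) converge by dominated convergence. The limit is as in Lemma 3.1(a).

*Case 2: $\rho_j/\epsilon_j\to\infty$ and $\rho_j\to0$.* Rescale lengths by $\rho_j^{-1}$ and time by $\rho_j^{-2}$, and divide the components of $h_j$ by $\omega_j$. Both terms in (3.3) disappear locally away from $\{r=0\}$. After lifting to the double cover, the limit is as in Lemma 3.1(b).

*Case 3: $\rho_j$ is bounded below.* Divide $h_j$ by $\epsilon_j^3$. We have $\epsilon(t_j+t)^3/\epsilon_j^3\to e^{-3t/2}$. The first term in (3.3) disappears locally away from $\{r=0\}$, and the averages converge by dominated convergence. The limit is as in Lemma 3.1(c).

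In each case the bound on $\|h_j\|_2$ gives local convergence with two spatial derivatives and one time derivative, along a subsequence. The limit is nonzero at the limit of the points $(P_j,0)$. If the rescaled initial times stay bounded, the limit vanishes at the initial time, because $\|h_j(0)\|_{\rm in}\to0$. In particular its time interval does not reduce to a point. This contradicts Lemma 3.1. ∎

### III.3. ESTIMATES FOR THE MODULATION PARAMETERS

In this subsection $(g,\zeta,\gamma)$ solves (2.14) on $[0,T]$ with admissible parameters. We assume that $\|h(0)\|_{\rm in}\le\epsilon_0$ and that

$$\text{(A.3)}\qquad\|h\|_2\le\Lambda$$

for a constant $\Lambda\ge1$. We take $\epsilon_0$ small in terms of $\Lambda$, and write $\lesssim_\Lambda$ when the implied constant also depends on $\Lambda$.

The normalized parameters satisfy

$$\partial_tz_p=\Delta_\sigma z_p+\sigma^{11}z_p+m_p,\qquad m_p=\epsilon^{-4}\theta_p.\tag{3.5}$$

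By itself, (3.1) shows only that $m_p$ is bounded. The next lemma gains a power of $\epsilon$ from the orthogonality relation in (2.3).

**Lemma 3.3.** *We have $|m_p|\lesssim_\Lambda\epsilon$ and $\|m_p\|_{C^\alpha}\lesssim_\Lambda\epsilon^{1/2}$, where the latter norm is taken over $[t-1,t]\cap[0,T]$.*

**Proof.** Fix a unit vector $v$. Let $\phi=\chi(2r)\,o_\zeta(v)$, extended by zero on horizontal vectors. It is supported in $\{r\le\frac14\}$. At the given time we use $\sigma$-orthonormal coordinates on $B$. By (2.4) and (A.1),

$$|\phi|+|\partial_t\phi|+|\nabla_{H_i}\phi|+|\nabla_{H_i}\nabla_{H_i}\phi|\lesssim\epsilon^2\rho^{-4},\qquad|\Delta_L\phi|\lesssim\epsilon^2\rho^{-5}.\tag{3.6}$$

For the last bound, note that the Lichnerowicz Laplacian of the fibre annihilates $o_\zeta(v)$. Derivatives of the cutoff are supported where $\rho$ is comparable to one. Every other term of $\Delta_L\phi$ contains a horizontal derivative or a factor $K$ or $F$, and at most one vertical derivative.

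On the support of $\phi$ the fibres are minimal, and $H_i$ and $\mathbf t$ preserve their volume. Hence

$$\pi^2(\partial_t-\Delta_\sigma)(\theta\cdot v)=\int_{X_\zeta}(\partial_t-\Delta)\langle h,\phi\rangle.$$

We use the identity

$$\Delta\langle h,\phi\rangle=\langle\Delta_Lh,\phi\rangle-\langle h,\Delta_L\phi\rangle+2\operatorname{div}\langle h,\nabla\phi\rangle.$$

The vertical part of the divergence integrates to zero, so

$$\begin{aligned}
\pi^2(\partial_t-\Delta_\sigma)(\theta\cdot v)={}&\int\langle(\partial_t-\Delta_L)h,\phi\rangle\\
&+\int\Big(\langle h,(\partial_t+\Delta_L)\phi\rangle-2\sum_iH_i\langle h,\nabla_{H_i}\phi\rangle+\partial_t\hat g*h*\phi\Big).
\end{aligned}\tag{3.7}$$

We have $|h|+\rho|\nabla h|\lesssim_\Lambda\epsilon^3\rho^{-1}$ and $|\partial_t\hat g|\lesssim1$. By (3.6), the second integrand is $\lesssim_\Lambda\epsilon^5\rho^{-6}$. Its integral is $\lesssim_\Lambda\epsilon^3$.

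In the first integral we substitute (2.15). There are four contributions.

- By (2.3) and (3.1), the term $-o_\zeta(\epsilon^{-2}\theta)$ gives $-\pi^2\epsilon^{-2}\theta\cdot v$, with an error $\lesssim_\Lambda\epsilon^6$ from the cutoff.
- The tensor $\Xi_A(\bar h)$ is purely horizontal on the support of $\phi$, so it gives zero.
- The term $E$ gives $O(\epsilon^4)$, by (2.10).
- By (2.16), the term $Q$ gives at most $C\Lambda^2\int\epsilon^8\rho^{-8}\lesssim_\Lambda\epsilon^4$.

Altogether,

$$\big|(\partial_t-\Delta_\sigma+\epsilon^{-2})\,\theta\big|\lesssim_\Lambda\epsilon^3.\tag{3.8}$$

For small $\epsilon_0$ we have $(\partial_t+\epsilon^{-2})\epsilon^5\ge\frac12\epsilon^3$. By (3.1), $|\theta(\cdot,0)|\lesssim\epsilon_0^5$. The maximum principle gives $|\theta|\lesssim_\Lambda\epsilon^5$, which is the first assertion.

By (3.1) we also have $|\partial_sm|\lesssim_\Lambda\epsilon^{-1}$ and $|\partial_tm|\lesssim_\Lambda\epsilon^{-2}$. At two points at parabolic distance $\delta\le1$, the values of $m$ therefore differ by at most

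$$C_\Lambda\min\{\epsilon,\delta/\epsilon\}\le C_\Lambda\,\epsilon^{1-2\alpha}\delta^\alpha.$$

Since $\alpha=1/4$, this proves the second assertion. ∎

**Lemma 3.4.** *Under the same assumptions,*

$$\|z_p-z_0\|_{C^{2,\alpha}}\lesssim_\Lambda\epsilon_0^{1/2},\qquad\sup|\gamma-I|+\|\dot\gamma\|_{C^{\alpha/2}}\lesssim_\Lambda\epsilon_0^3,\qquad|\dot\gamma|\lesssim_\Lambda\epsilon^3.\tag{3.9}$$

*If the assumptions hold for every $T$, then $z_p(\cdot,t)$ converges uniformly, as $t\to\infty$, to a nowhere vanishing function $z_{p,\infty}$.*

**Proof.** By (A.2), $\sigma^{11}$ is close to $1$. So $\epsilon$ decays exponentially and $\int_0^T\epsilon^a\,dt\le C_a\epsilon_0^a$ for $a>0$. The bounds on $\gamma$ now follow from (3.2).

The difference $z_p-z_0$ solves (3.5) with zero initial data. Its Fourier frequencies $\xi$ belong to $(2\mathbb Z+1)\times(2\mathbb Z)^{d-1}$. For $\xi=(\pm1,0,\dots,0)$ the operator $\Delta_\sigma+\sigma^{11}$ acts as zero. For every other frequency $|\xi|^2\ge5$, so it acts by a number less than $-3$.

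By Lemma 3.3, the two lowest coefficients have time derivative $\lesssim_\Lambda\epsilon$. The sum of the remaining modes has $L^2$ norm $\lesssim_\Lambda\epsilon$, by Duhamel's formula. Thus $\|z_p-z_0\|_{L^2}\lesssim_\Lambda\epsilon_0$. The Schauder estimate and the Hölder bound on $m_p$ give the first inequality in (3.9).

If $T$ is arbitrary, the same argument shows that $z_p(\cdot,t)$ converges in $L^2$. By (A.1) the convergence is uniform, and $|z_{p,\infty}|\ge\frac12$. ∎

## IV. PROOF OF THE MAIN THEOREM

**Proof of Theorem 1.1.** For a small $\epsilon_0$, to be fixed in Step 1, let

$$\mathcal U=\big\{g_0\ \text{smooth}:\ \|g_0-\hat g(0)\|_{\rm in}<\epsilon_0\big\}.$$

This set contains $\hat g(0)$ and is open in the $C^3$ topology. Given $g_0\in\mathcal U$, let $(g,\zeta,\gamma)$ solve (2.14). At each time $g(t)$ is isometric to the Ricci flow starting from $g_0$, so it suffices to study $g(t)$.

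**Step 1. Global existence.** For admissible parameters, (2.9) gives

$$\|E\|_*\lesssim\sup\frac\epsilon\rho\le1.$$

Let $C_1=C_1(n)$ be a bound for $\|E\|_*$.

At $t=0$, the equations and (3.1)–(3.3) give

$$\|\partial_tz_p(\cdot,0)\|_{C^\alpha}\lesssim\epsilon_0^{3/4},\qquad|\dot\gamma(0)|\lesssim\epsilon_0^4.$$

They also bound $\rho^2\omega^{-1}|\partial_th(0)|_{0,\alpha}$ by a constant depending only on $n$. The solution is smooth, so on a short time interval (A.1) and (A.2) hold strictly and $\|h\|_2\le C_2(n)$. Fix

$$\Lambda=2C_0(C_1+1)+2C_2.$$

Suppose that (A.1)–(A.3) hold on $[0,T]$. Since $\omega\le\epsilon_0^2$, (2.16) gives $\|Q\|_*\lesssim\epsilon_0^2\Lambda^2$. By (2.15) and Lemma 3.2,

$$\|h\|_2\le C_0\big(C_1+C\epsilon_0^2\Lambda^2+\epsilon_0\big)\le\Lambda/2,$$

provided that $\epsilon_0$ is small. This improves (A.3). After decreasing $\epsilon_0$ once more, (3.9) improves (A.1) and (A.2) by a factor of two.

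None of these choices depends on $T$ or on $g_0\in\mathcal U$. By continuity and Lemma 2.4, the solution exists for all time and satisfies (A.1)–(A.3) on every interval. In particular,

$$|h|+\rho|\nabla h|+\rho^2|\nabla^2h|\lesssim\epsilon^3\rho^{-1}\le\epsilon^2\qquad\text{on }M\times[0,\infty).\tag{4.1}$$

We now fix $\epsilon_0$. The constants denoted by $C$ below may depend on it.

**Step 2. The limit space.** By (3.9), $\gamma(t)$ converges exponentially to some $(A_\infty,\sigma_\infty)$. The distance between the hyperplanes $\{s^1=0\}$ and $\{s^1=\pi\}$ for $\sigma_\infty$ is $L=\pi/\sqrt{\sigma_\infty^{11}}$. Hence $\lambda=\sigma^{11}_\infty$. Since $\sigma^{11}-\lambda$ is integrable in time,

$$e^{\lambda t}\epsilon(t)^2\longrightarrow c_\infty\in(0,\infty).\tag{4.2}$$

Fix a small $\delta>0$. On $\{r\ge\delta\}$, in the coordinates $(x,s)$, the metric $\hat g(t)$ converges uniformly to $\beta_{A_\infty}+\sigma_\infty$.

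For large $t$, each component of $\{r\le\delta\}$ has volume $O(\delta^4)$ and fibres of diameter $O(\delta)$. Horizontal curves stay in that component, and the projection to $(B,\sigma)$ is a Riemannian submersion. So distances within it agree with distances in $B$ up to $O(\delta)$. Letting $\delta\to0$ and using (4.1), we obtain (i).

**Step 3. The full curvature and the Ricci curvature.** By (4.1) and (2.9),

$$|\mathrm{Rm}(g)-\mathrm{Rm}(\hat g)|\lesssim\epsilon^3\rho^{-3},\qquad|\mathrm{Ric}(g)|\lesssim\epsilon^3\rho^{-3}\le1.\tag{4.3}$$

This proves the first bound in (iii).

Let $\kappa=\max|\mathrm{Rm}(g_X)|>0$, so that $\max|\mathrm{Rm}(g_\zeta)|=\kappa/|\zeta|$. By (4.3) and Lemmas 2.3 and 3.4,

$$\epsilon(t)^2\max_M|\mathrm{Rm}(g(t))|\longrightarrow\frac{\kappa}{\min_{p,s}|z_{p,\infty}(s)|}\in(0,\infty).$$

Together with (4.2), this proves (ii).

By (2.9) and (4.3), points of maximal curvature satisfy $r\le C\epsilon$. Around such points $\epsilon^{-2}\hat g$ subconverges to $X_z\times\mathbb R^d$ for some $z\ne0$, as in Case 1 of Lemma 3.2. By (4.1), $\epsilon^{-2}g$ has the same limit. The rescaled Ricci flows have bounded curvature on backward time intervals of length one. Shi's derivative estimates [17] therefore make the convergence smooth. This proves (iv).

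**Step 4. The scalar curvature.** Along the first equation of (2.14),

$$\big(\partial_t-g^{ab}\nabla_a\nabla_b\big)R=2|\mathrm{Ric}(g)|_g^2\lesssim\epsilon^3\rho^{-3},\tag{4.4}$$

where $\nabla$ is still the connection of $\hat g$.

On $X_\zeta$, a function of $u=r^4$ has Laplacian $16\,\partial_u(u\varrho^2\partial_u\,\cdot\,)$. Hence

$$\Delta_{g_\zeta}\varrho^{-1}=-4\varrho^{-3}\Big(1-\frac{3r^4}{4\varrho^4}\Big)\le-\varrho^{-3}.$$

Put $b=\epsilon^3\varrho^{-1}$ on $\{r\le\frac14\}$. Since $H_i$ and $\mathbf t$ preserve $r$, (A.1) gives $|\partial_tb|+|H_iH_jb|\lesssim b$. Also $|g^{ab}-\hat g^{ab}|\lesssim\epsilon^2$ and $|\nabla^2b|\lesssim\epsilon^3\varrho^{-3}$. It follows that, for a small fixed $r_0$ and a large $t_0$,

$$\big(\partial_t-g^{ab}\nabla_a\nabla_b\big)b\ge\tfrac12\epsilon^3\varrho^{-3}\qquad\text{on }\{r\le r_0\}\times[t_0,\infty).$$

By (4.3), $|R|\le C\epsilon^3$ on $\{r\ge r_0\}$. Comparing $\pm R$ with a large multiple of $b$ and using (4.4), we get $|R|\le C\epsilon^3\rho^{-1}\le C\epsilon^2$ everywhere. By (4.2), this is the second bound in (iii). ∎

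**Proof of Corollary 1.2.** Let $\widetilde M$ be the double cover of $M$ on which $s^1$ has period $2\pi$.

The manifolds $N_\zeta$ form a smooth fibre bundle over a product of sixteen punctured three-dimensional balls. This product is simply connected, and the fibre is the Kummer K3 surface. The manifold $\widetilde M$ is the pullback of this bundle by the map $s\mapsto(\epsilon_0^2z_0(s))_p$. That map factors through a circle, so it is null-homotopic. Hence $\widetilde M$ is diffeomorphic to $K3\times T^{n-4}$.

Lift any of the flows in Theorem 1.1 to $\widetilde M$. The curvature bounds are unchanged, the volume doubles, and the diameter remains bounded. ∎
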